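# Universal Scaling with Power-Law Accuracy at the Two-Dimensional Mott Transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that near either edge of any Mott lobe of the 2D Bose-Hubbard model at small $J/U$, the singular pressure equals that of a continuum Bose gas with the same effective mass and scattering length. The error is $O(E^{2+\epsilon})$ for every $\epsilon<1/32$, where $E=\max(T,|\mu-\mu_c|)$. The bound is uniform across the normal, Berezinskii-Kosterlitz-Thouless (BKT) and superfluid regimes, and it is smaller than every logarithmic correction to scaling. It yields a two-variable collapse of *in-situ* density data, a determination of $\mu_c$ with error $O(T^{1+\epsilon})$, and the energy of the doped Mott insulator beyond leading order.

---

High-resolution *in-situ* imaging [1] has made the equation of state of lattice bosons measurable near the superfluid-to-Mott insulator transition [2]. Following the proposals of Refs. [3,4], Fang *et al.* [5] found by quantum Monte Carlo that 2D density profiles near a lobe edge collapse onto a one-variable law, $n_s=T\,G((\mu-\mu_c)/T)$. Such a collapse was later observed at the vacuum edge [6]. However, $d=2$ is the upper critical dimension, and this law has slowly decaying logarithmic corrections [7]. Rançon and Dupuis [8] used the renormalization group to predict a two-variable form that contains them (see also [9]). To our knowledge their prediction has been neither proved nor given an error bound. Rigorous work covers the continuum 2D gas to fixed order in the inverse logarithm [10–12], the leading energy of the dilute 3D lattice gas [13], and the lowest-order Mott boundary of hard-core bosons [14].

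In this paper, we prove the two-variable law, with a power-law error, at every lobe edge for small $J/U$ and with no cutoff on the occupation numbers. We compare the lattice model with the continuum gas without solving either, so the BKT region needs no separate treatment. We first reduce the doped insulator to hard-core bosons and define their scattering length. We then pass to periodic boxes holding few particles, where the two spectra can be compared level by level. Finally, we draw the consequences for density imaging.

We consider the square-lattice model
$$H_{\rm BH}=-J\sum_{\langle xy\rangle}(b_x^\dagger b_y+{\rm h.c.})+\frac U2\sum_x n_x(n_x-1),\tag{1}$$
with pressure $P(\mu,T)$ and with $\hbar$, $k_B$ and the lattice constant set to one. An edge is labeled by the filling $n_0$ and a sign: $s=+1$ for particle doping ($n_0\ge0$) and $s=-1$ for hole doping ($n_0\ge1$).

For the reference gas, fix a smooth, radial, compactly supported $v\ge0$ with $v(0)>0$ and unit scattering length. This means that the regular radial solution of $(-2\Delta+v)f=0$ is proportional to $\ln|x|$ outside the support. Let
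$$H_{\rm gas}=\frac1{2m}\Big[-\sum_i\Delta_i+\sum_{i<j}a^{-2}v\Big(\frac{x_i-x_j}{a}\Big)\Big].\tag{2}$$
By dimensional analysis, its pressure at chemical potential $\delta$ is exactly
$$p_{\rm gas}(\delta,T)=mT^2\,\Phi(\delta/T,\;ma^2T).\tag{3}$$

Our main result is the following. *For each edge and all sufficiently small $J/U>0$ there are constants $e_M$, $\mu_c$, $m>0$ and $a>0$ with this property. Put $\delta=s(\mu-\mu_c)$, $E=\max(T,|\delta|)$ and $P_s=P-(\mu n_0-e_M)$. Then, for every $0<\epsilon<1/32$ and all small $E$,*
$$\big|P_s(\mu,T)-p_{\rm gas}(\delta,T)\big|\le C E^{2+\epsilon},\tag{4}$$
*where $C$ is independent of $\mu$ and $T$. With $(\mu_0,\tau)=(Un_0,n_0+1)$ for $s=+1$ and $(Un_0-U,n_0)$ for $s=-1$,*
$$\mu_c=\mu_0-4s\tau J+O(J^2/U),\quad \frac1{2m}=\tau J+O(J^2/U),\quad a=\frac{e^{-\gamma}}{\sqrt8}+O(J/U).\tag{5}$$
*At the vacuum edge, Eq. (4) holds for every $J/U>0$, with $\mu_c=-4J$, $1/2m=J$ and $a=e^{-\gamma-4\pi J/U}/\sqrt8$.*

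Here $\gamma$ is Euler's constant. The case $T=0$ follows by continuity, so we take $T>0$ in the proof.

The first step is to remove the Mott background. We use a continuous unitary transformation that decouples only the sectors with few quasiparticles, an idea taken from Ref. [15]. Convergent transformations of related kinds are known [16], but we need two-particle sectors and unbounded occupations, so we give the construction.

Set $U=1$ and $c_x=s(n_x-n_0)$. Apart from the atomic Mott energy, the grand canonical Hamiltonian is
$$H_{\rm at}+JV-s(\mu-\mu_0)\sum_xc_x,\qquad H_{\rm at}=\tfrac12\sum_xc_x(c_x-1),$$
where $JV$ is the hopping. A site has one of three types: *empty* if $c_x=0$, a *defect* if $c_x=1$, and *high* otherwise. A high site has atomic energy at least $\max(1,|c_x|/2)$.

A *monomial* $M$ with finite support $Z$ acts as $|c\rangle\mapsto F(c)|c'\rangle$ on $Z$ and as the identity elsewhere. The shift $c'-c$ is a fixed vector with zero sum. The amplitude $F$ vanishes unless each site of $Z$ has prescribed input and output types, which are not both empty. We define
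$$|M|=\sup_c\frac{|F(c)|}{\omega(c)},\qquad \omega(c)=1+\max_{x\in Z}\min(|c_x|,|c'_x|).$$
Each hopping term is a finite sum of monomials of finite norm. If one side of $M$ has no high site, then $M=\alpha|c'\rangle\langle c|$ is a single matrix element and $|\alpha|\le2|M|$.

We call $M$ *forbidden* if one side has a high site while the other has no high site and at most two defects. Let $e\ge1$ be the atomic energy of the high side. That side has at most $e$ high sites and, by charge conservation, at most $2+2e$ defects. Hence
$$\nu:=\sum_{x\in Z}(1+|c_x|+|c_x'|)\le Ce .$$
For translation-invariant sums $X$ of monomials, and $A$ of forbidden monomials, let
$$\|X\|_j=\sum(1+|Z|)^j3^{|Z|}|M|,\qquad \|A\|_*=\sum3^{|Z|}|\alpha|\,\nu ,$$
where the sums run over terms modulo translations. These norms satisfy
$$\|[X,A]\|_0\le2\|X\|_1\|A\|_*.\tag{6}$$

To prove Eq. (6), multiply a monomial $M$ on $Y$ by $\alpha|c'\rangle\langle c|$ on an overlapping set $Z$, in either order. The product has norm at most $|M||\alpha|\max_{x\in Y\cap Z}(1+|c_x|+|c'_x|)$. Summing this maximum over the translates of $Y$ gives at most $|Y|\nu$. The product is a monomial except at overlap sites carrying $|0\rangle\langle0|$. There we substitute the identity minus the projectors onto the other two types. This costs a weight $1+3+3$, which is less than the weight $3^2$ available at an overlap site.

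Now let $\partial_J\mathcal U=\mathcal UA$ with $A=\sum J^nA_n$ and $\mathcal U(0)=1$. Write $\mathcal U^\dagger V\mathcal U=\sum J^nV_n$ and $\mathcal U^\dagger(H_{\rm at}+JV)\mathcal U=H_{\rm at}+D$ with $D=\sum_{n\ge1}J^nD_n$. Requiring that $D$ have no forbidden part gives
$$\begin{aligned}X_n&=V_n+\sum_{p=1}^n[D_p,A_{n-p}],& [H_{\rm at},A_n]&=-X_n^{\rm f},\\ (n+1)D_{n+1}&=X_n-X_n^{\rm f},& (n+1)V_{n+1}&=\sum_{p=0}^n[V_p,A_{n-p}],\end{aligned}\tag{7}$$
where $X_n^{\rm f}$ is the forbidden part of $X_n$. Solving for $A_n$ divides each forbidden term by $\pm e$. Thus $A_n$ is anti-Hermitian and $\|A_n\|_*\le C\|X_n\|_0$.

By induction, every support in $V_n$, $X_n$, $A_n$ and $D_{n+1}$ lies in a connected set of at most $n+1$ bonds. The factor $n+1$ in Eq. (7) therefore compensates the factor $1+|Z|$ in $\|\cdot\|_1$. It follows that $\|D_{n+1}\|_1\le C\|X_n\|_0$, and that $y_n=\|V_n\|_1+\|X_n\|_0$ obeys
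$$y_{n+1}\le C\sum_{p=0}^ny_py_{n-p}.$$
Comparison with the Catalan numbers gives $y_n\le C^{n+1}$, so all the series converge for small $J$.

On a torus of side $L$, each particle-number sector is finite-dimensional, and the series define a true unitary transformation. Its terms agree with those on $\mathbb Z^2$ below order $L/2-2$. The remaining terms are exponentially small in $L$ and do not affect the limiting pressure. The construction preserves the symmetries of the square lattice.

The monomials of $D$ with no high site have the form $h(I,I')d_I^\dagger d_{I'}$, with $|I|=|I'|$, $d_I=\prod_{x\in I}d_x$ and $d_x=|0\rangle\langle1|$. The constant term, added to the atomic energy, defines $e_M$. The one-body term has dispersion
$$s(\mu_c-\mu_0)+\frac{\varepsilon(k)}{2m},\qquad\varepsilon(k)=k^2+O(k^4),$$
which defines $\mu_c$ and $m$. At first order there is only nearest-neighbor hopping of amplitude $-\tau J$, and this gives the first two formulas in Eq. (5). Let $H^+$ be the sum of the monomials with no high site, with the constant and the band minimum subtracted.

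The remaining monomials are of two kinds.

- If both sides have a high site, then $\pm(M+M^\dagger)\le C|M|\,H_{{\rm at},Z}$. This holds because $\omega\le3H_{{\rm at},Z}$ on both sides.
- If only one side has a high site, the other has a set $I$ of at least three defects, and $\pm(M+M^\dagger)\le|\alpha|(H_{{\rm at},Z}+d_I^\dagger d_I)$. Such terms first occur at order $J^2$.

Their sum is thus bounded below by $-CJH_{\rm at}-W'$, where $W'$ is an $O(J^2)$ interaction among three or more defects. Put $H^-=H^+-W'$, and let $p^\pm$ be the pressures of the hard-core models $H^\pm$. Then
$$p^+(\delta,T)\le P_s\le p^-(\delta,T)+Ce^{-U/2T}.\tag{8}$$
The lower bound follows by restricting to states with no high site. For the upper bound, fix the high sites and their occupations. Then $H^-$ acts as its compression to states in which those sites are empty, and compression can only lower the partition function. Summing over the occupations of the high sites gives the last term.

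It remains to prove Eq. (4) for $p^\pm$. We use units with $2m=1$ and let $H$ denote either $H^+$ or $H^-$:
$$H=K+\sum_{|I|=|I'|\ge2}h(I,I')\,d_I^\dagger d_{I'},\qquad \sum e^{{\rm diam}(I\cup I')}|h(I,I')|=O(J/U).\tag{9}$$
The last sum is modulo translations. The kinetic energy $K$ has dispersion $\varepsilon(k)=4-2\cos k_x-2\cos k_y+O(J/U)k^4$. Each term of $H$ is the compression of the corresponding bosonic operator to the hard-core subspace.

Since $d_y^2=0$, we have $\|d_xd_y\psi\|\le\|(d_x-d_y)\psi\|$. Telescoping along a path gives
$$\sum_{\text{translates of }I}d_I^\dagger d_I\le C({\rm diam}\,I)^2K\qquad(|I|\ge2).\tag{10}$$
Therefore $H\ge K/2$ for small $J/U$.

The second step defines the scattering length. It involves only the one- and two-body terms, which $H^+$ and $H^-$ share. Let $W_\kappa$ be the two-body interaction in the relative coordinate, at total momentum $\kappa$. Let
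$$g(x)=4\pi\int_{\rm BZ}\frac{d^2k}{(2\pi)^2}\frac{1-e^{ikx}}{2\varepsilon(k)}=\ln|x|+\gamma+\ln\sqrt8+O(J/U)+o(1),$$
where the expansion is for $|x|\to\infty$. The Green function of $2\varepsilon(-i\nabla)$ that vanishes at the origin is
$$G_D(x,y)=[g(x)+g(y)-g(x-y)]/4\pi .$$
It is bounded by $C|y|$ and tends to $g(y)/4\pi$ as $|x|\to\infty$. By Eq. (9), the equation $f=g-G_DW_0f$ can be solved by iteration. The solution is even and satisfies
$$f(0)=0,\qquad(2\varepsilon+W_0)f=0\ \text{ for }x\ne0,\qquad f(x)=\ln(|x|/a)+o(1).\tag{11}$$
This defines $a$ and completes Eq. (5). The source $\sigma=-2\varepsilon f$ decays exponentially, has sum $4\pi$, and equals $W_0f$ away from the origin.

We take the gas with this value of $a$, and from now on $v$ denotes its rescaled potential. Its zero-energy solution $f_c$ equals $\ln(|x|/a)$ at large distance. The corresponding source $\sigma_c=vf_c=2\Delta f_c$ also has integral $4\pi$.

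The third step reduces both models to small boxes. From here on, $\lesssim$ and $O(\cdot)$ hide constants and powers of $|\ln E|$. Lattice terms of range larger than $R=(\ln E)^2$ are smaller, per site, than any power of $E$. We drop or restore them freely. In this step $H$ stands for either the lattice model or the gas, and $N$ is the particle number.

Divide a torus of side $L\ge E^{-1/2}$ into Neumann cells with sides comparable to $\xi$. For a function $u$ on a cell and any point $y$ of that cell, the 2D Poincaré and Sobolev inequalities give
$$\|u\|^2\le C\xi^2\ln\xi\;\Big(\|\nabla u\|^2+\int v(x-y)|u|^2\Big).$$
On the lattice the same holds with the potential term replaced by the condition $u(y)=0$. Apply this to every particle that shares its cell with another. We obtain
$$H\ge \frac{c\,(N-L^2/\xi^2)}{\xi^2\ln\xi}.$$
Choosing $\xi^2$ to be a small multiple of $1/(E|\ln E|)$ gives
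$$H/2-2EN\ge K/8+EN-CE^2|\ln E|L^2 .$$
The right side describes an ideal gas with negative chemical potential. Put $Y=H/2+EN$. For $T,|\delta|\le E$ it follows that
$${\rm Tr}\,e^{-(H-\delta N-Y)/T}\le e^{\Lambda_L/T},\qquad \Lambda_L=CE^2|\ln E|L^2.\tag{12}$$
The partition function is at least one. Hence the torus pressure $p_L$ and the kinetic energy density are $O(E^2)$, and the density is $O(E)$.

We now adapt the classical comparison of boundary conditions [17]. Let $\lambda=\lceil E^{-1/2}\rceil$, $\ell\ge10\lambda$ and $\ell'=\ell+3\lambda$. Choose a cutoff $\vartheta\ge0$, supported in a square of side $\ell+\lambda$, with $|\nabla\vartheta|\le C/\lambda$. We require that its translates $\vartheta_i$ by $\ell\mathbb Z^2$ obey $\sum_i\vartheta_i^2=1$. There are two one-particle isometries.

- The map $u\mapsto(\vartheta_iu)_i$ sends a torus of side $j\ell$ into $j^2$ separate tori of side $\ell'$.
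- The map $u\mapsto\vartheta u$ unfolds a torus of side $\ell$ into the plane. We place $j^2$ independent copies, at spacing $\ell'$, in a torus of side $j\ell'$.

The second quantizations of these maps preserve entropy, particle number and the hard-core constraint. Apply them to the Gibbs states, which are translation invariant. Each term $d_I^\dagger d_{I'}$ is multiplied by
$$\sum_i\prod_{x\in I}\vartheta_i(x)\prod_{y\in I'}\vartheta_i(y)\in[0,1],$$
and this factor equals one away from the overlap strips. For one-body terms it differs from one by at most $C|x-y|^2/\lambda^2$. The other terms are controlled by Eq. (10). In the continuum the potential energy decreases, and the kinetic energy acquires the usual term $\sum_i|\nabla\vartheta_i|^2$.

The strips occupy a fraction $O(\lambda/\ell)$ of the area, so the energy density rises by at most $O(E^2\lambda/\ell)$. The Gibbs variational principle gives
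$$p_{j\ell}\le(\ell'/\ell)^2p_{\ell'}+O(E^2\lambda/\ell),\qquad p_\ell\le(\ell'/\ell)^2p_{j\ell'}+O(E^2\lambda/\ell).$$
Letting $j\to\infty$, we find for both models
$$|p-p_\ell|\lesssim E^{3/2}/\ell .\tag{13}$$

The fourth step compares the two models on a torus of side $\ell\le1/E$ with $1\le N\le\ell$ particles. We identify lattice wave functions with continuum functions whose momenta all lie in the Brillouin zone, and write $\Pi$ for the projector onto them. For $\ell^{-2}\le\Lambda\le1$, let $G_c=(H_{\rm gas}+\Lambda)^{-1}$. Let $G=(H+\Lambda)^{-1}$, extended by zero off the hard-core subspace. We claim that
$$\|G-G_c\|\lesssim N^7\Lambda^{-1/2}.\tag{14}$$
Resolvent limits for contact interactions at fixed $N$ are known [18]. What matters here is the polynomial dependence on $N$. As in homogenization theory, we correct the solution of one problem at short distances to make it an approximate solution of the other.

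We repeatedly use the bound
$$\|1_{|y-y_0|\le R}\,u\|\lesssim\|(k_y^2+\Lambda)^{1/2}u\|,\tag{15}$$
where $y$ is the position of one particle, $k_y$ is its momentum, and $y_0$ may depend on the other coordinates. For $|k_y|\le2\pi$ it follows from the Cauchy-Schwarz inequality and $\ell^{-2}\sum_{|k|\le2\pi}(k^2+\Lambda)^{-1}\lesssim1$. For larger momenta it is immediate.

Fix a symmetric $u$ with $\|u\|=1$, and let $\phi=G_cu$. Single out the pair $12$, with $x=x_1-x_2\in\mathbb R^2$. We write $\phi(x)$ for $\phi$ as a function of the remaining coordinates $((x_1+x_2)/2,x_3,\dots,x_N)$, and $\|\phi(x)\|$ for its $L^2$ norm in them. The conjugate momenta are $t=(\kappa,k_3,\dots,k_N)$. The continuum kinetic energy is
$$K_c=-2\Delta_x+Q,\qquad Q=\kappa^2/2+\sum_{i\ge3}k_i^2 .$$
We put $B=(Q+\Lambda)^{1/2}$. The kernel $\Gamma_b(y)=K_0(b|y|/\sqrt2)/4\pi$ of $(-2\Delta+b^2)^{-1}$ obeys
$$b\Gamma_b+|\nabla\Gamma_b|\le\frac{Ce^{-b|y|/2}}{|y|},\qquad \int d^2y\,\sup_{b\ge\sqrt\Lambda}\min(1,b)\,(b\Gamma_b+|\nabla\Gamma_b|)\lesssim1 .\tag{16}$$

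Since $v\ge0$, we have $|\phi|\le\phi_0:=(K_c+\Lambda)^{-1}|u|$ pointwise. Applying Cauchy-Schwarz at each $t$ gives $\|B\phi_0(x)\|\lesssim1$. In particular $\|\phi(x)\|\lesssim\Lambda^{-1/2}\le\ell$.

Let $r=\sum_{ij\neq12}v_{ij}\phi$. Each pair in this sum contains a particle other than 1 and 2. Applying Eq. (15) and its adjoint to that particle gives
$$\sup_x\|(1+B^{-1})r(x)\|\lesssim N^2 .$$
Now $(-2\Delta_x+v_{12}+B^2)\phi=u-r$, and at each $t$ the Green function of this operator lies between $0$ and $\Gamma_B$. We treat $u$ by Cauchy-Schwarz as before, and $r$ by the integral in Eq. (16). This gives
$$\sup_x\|B\phi(x)\|\lesssim N^2.\tag{17}$$

Next we show that $\phi$ has the zero-energy profile at short distance. Write $\phi=\Gamma_B*(u-r-v_{12}\phi)$, where $v_{12}$ is $v$ plus its periodic images. For $|x|\le\ell/4$, three of the contributions differ from their values at $x=0$ by $O(N^2(1+|x|))$.

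- For $r$, this follows from Eq. (16).
- For the periodic images, use $|\nabla\Gamma_b|\le Ce^{-b|y|/2}/|y|$ together with $\|\phi(y)\|\lesssim\ell$.
- For $u$, use Cauchy-Schwarz. The difference $|\Gamma_b(y-x)-\Gamma_b(y)|$ is at most $C|\ln(|y-x|/|y|)|$ everywhere, and at most $C|x|e^{-b|y|/4}/|y|$ for $|y|>2|x|$.

In the remaining contribution, from $v$ itself, we insert $\Gamma_b(y)=-\ln|y|/4\pi+{\rm const}(b)+O(b|y|)$ and use Eq. (17). Define
$$q_0=\frac1{4\pi}\int v(x)\phi(x)\,d^2x,\qquad \theta(x)=\phi(x)-f_c(x)q_0 .$$
Then $\int v\theta=0$. Since $f_c=-\ln a+(4\pi)^{-1}\ln|\cdot|*\sigma_c$, we obtain
$$\theta(x)=\theta_0+\frac1{4\pi}\int\ln|x-y|\,v(y)\theta(y)\,d^2y+O(N^2(1+|x|)),$$
with $\theta_0$ independent of $x$.

Take the scalar product of this equation with $v\theta$. The term $\theta_0$ drops out, and the logarithmic kernel is negative on neutral distributions. Hence $\int v\|\theta\|^2\lesssim N^4$. Averaging the equation against $v$ then gives $\|\theta_0\|\lesssim N^2$.

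Let $q$ be the part of $q_0$ with $Q\le1/4$. By Eq. (17), $\|q-q_0\|\lesssim N^2$. We conclude that
$$\phi(x)=f_c(x)\,q+O(N^2(1+|x|)),\qquad\|Bq\|\lesssim N^2,\qquad\|q\|\lesssim\Lambda^{-1/2}.\tag{18}$$
For $|x|>\ell/4$ the first statement follows from $\|\phi(x)\|\lesssim\ell$.

We can now build the lattice trial function. Let $\zeta(k)$ be smooth and radial, with values in $[0,1]$, equal to 1 for $|k|\le1$ and to 0 for $|k|\ge3/2$. Put $S=\prod_i\zeta(k_i)$. On $\mathbb Z^2$ define $f_S=\zeta(-i\nabla)^2f_c$ and $w=f-f_S$.

Because the scattering lengths agree, $w$ vanishes at infinity. Its Fourier transform therefore has no part concentrated at $k=0$, and equals
$$\hat w(k)=\frac{\zeta(k)^2\hat\sigma_c(k)}{2k^2}-\frac{\hat\sigma(k)}{2\varepsilon(k)}.\tag{19}$$
Both $\hat\sigma$ and $\hat\sigma_c$ are $4\pi+O(k^2)$. Thus $\hat w$ is bounded and $|\nabla\hat w|\le C/|k|$. We set $\hat w(0)=0$.

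Let $(w\otimes q)_{12}$ be the torus function with Fourier coefficients $\hat w(k)\hat q(t)$, where $k_{1,2}=\kappa/2\pm k$. We use the same notation for other pairs and other profiles. Define
$$\psi_1=S\phi+\sum_{i<j}(w\otimes q)_{ij}.$$
Since $\|(1-S)\phi\|\le\|K_c^{1/2}\phi\|\le\Lambda^{-1/2}$, we have $\|\psi_1-\phi\|\lesssim N^2\Lambda^{-1/2}$. The function $\psi_1$ has two further properties:
$$\psi_1(x)=f(x)\,q+O(N^4)\qquad(x\in\mathbb Z^2,\ |x|\le R),\tag{20}$$
$$\Big\|(K+\Lambda)^{-1/2}\Big[(K+\Lambda)\psi_1-\Pi u+\sum_{i<j}(\sigma\otimes q)_{ij}\Big]\Big\|\lesssim N^4.\tag{21}$$
Here $K$ acts without the hard-core constraint.

To prove Eq. (20), note that at fixed $t$ the operator $S$ is a convolution in $x$ with a uniformly rapidly decaying kernel. On the support of $\hat q$, this kernel differs from that of $\zeta^2$ by $O(|\kappa|)$. Equation (18) then gives $(S\phi)(x)=f_S(x)q+O(N^2)$.

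The term $(w\otimes q)_{12}$ equals $w(x)q+O(1)$, because the Riemann sum for $w(x)$ has error $O(1/\ell)$ and $\|q\|\lesssim\ell$. For any other pair $ij$, at least one of the particles 1 and 2 lies outside the pair. Applying Eq. (15) to that particle bounds the contribution of $ij$ by $O(\|Bq\|)=O(N^2)$. Summing over pairs proves Eq. (20).

To prove Eq. (21), write
$$(K+\Lambda)S\phi=\mathcal R\Big(u-\sum_{i<j}v_{ij}\phi\Big),\qquad \mathcal R=S\,\frac{K+\Lambda}{K_c+\Lambda}.$$
On the Brillouin zone, $|\mathcal R-1|\le C\min(1,K_c)$. Replacing $\mathcal Ru$ by $\Pi u$ therefore costs $O(1)$ in the norm of Eq. (21). By Eq. (18) and the adjoint of Eq. (15), replacing $v_{ij}\phi$ by $(\sigma_c\otimes q)_{ij}$ costs $O(N^2)$ per pair.

What remains for each pair is $\hat q(t)$ multiplied by
$$-\mathcal R\,\hat\sigma_c+(K+\Lambda)\hat w+\hat\sigma .$$
By Eq. (19), this symbol vanishes at $t=0$, $\Lambda=0$. On the support of $\hat q$, Taylor expansion gives
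$$K+\Lambda=2\varepsilon(k)+O(B^2),\qquad K-K_c=2[\varepsilon(k)-k^2]+O(B^2k^2+B^4).$$
Hence $\mathcal R=\zeta^2\varepsilon/k^2+O(B)$, and the symbol is $O(B)$ uniformly in $k$. Summing over $k$ as in Eq. (15) bounds its contribution by $O(\|Bq\|)=O(N^2)$ per pair. This proves Eq. (21).

Finally, let $\psi$ be the projection of $\psi_1$ onto the hard-core subspace. Since $f(0)=0$, Eq. (20) gives $\|\psi-\psi_1\|\lesssim N^5$. Take any symmetric hard-core state $\chi$ with $\|(K+\Lambda)^{1/2}\chi\|\le1$. By Eq. (15), $\|\chi(x)\|\lesssim1$. We estimate the three parts of $\langle\chi,(H+\Lambda)\psi-u\rangle$.

- *Kinetic term.* By Eq. (21) and $K\le CN$, we have $\langle\chi,(K+\Lambda)\psi-u\rangle=-\sum_{i<j}\langle\chi,(\sigma\otimes q)_{ij}\rangle+O(N^{11/2})$.
- *Two-body terms.* For each pair, $\psi(x)=f(x)q+O(N^5)$ within the range of the interaction. Also $W_\kappa=W_0+O(|\kappa|)$, $W_0f=\sigma$ for $x\neq0$, and $\chi(0)=0$. The pair therefore contributes $\langle\chi,(\sigma\otimes q)_{ij}\rangle+O(N^5)$. The main terms cancel those of the kinetic part, and the errors add up to $O(N^7)$.
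- *Terms with three or more particles.* These are bounded by $\sum|h|\,\|d_I\chi\|\,\|d_{I'}\psi\|$. Equation (10) gives $\sum|h|\,\|d_I\chi\|^2\lesssim1$. By Eqs. (15), (18) and (20), the part of $\psi$ with three given particles within distance $R$ has norm $O(N^4)$. Thus $\sum|h|\,\|d_{I'}\psi\|^2\lesssim N^3N^8$, and these terms contribute $O(N^{11/2})$.

The total is $O(N^7)$. Since $H\ge K/2$, we get $\|Gu-\psi\|\lesssim N^7\Lambda^{-1/2}$. Together with $\|\psi-\phi\|\lesssim N^5\Lambda^{-1/2}$, this proves Eq. (14). For $N=1$ the same argument applies with no pair terms.

To complete the proof, choose $\ell=\lceil E^{-17/32}\rceil$ and $\Lambda=4\Lambda_\ell=O(E^{15/16})$. By Eq. (12), the states with $Y>2\Lambda_\ell$ contribute at most $e^{-\Lambda_\ell/E}$ to either partition function, which is negligible. All other states have $N\lesssim E^{-1/16}$ and energy at most $\Lambda$.

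For these $N$, Eq. (14) gives $\Lambda\|G-G_c\|\lesssim E^{1/32}\ll1$. By the min-max principle, each level below $\Lambda$ in one model differs from the corresponding level of the other by $O(N^7\Lambda^{3/2})=O(E^{31/32})$. Dividing by $\ell^2$, the two torus pressures differ by $O(E^{65/32})$. The error in Eq. (13) has the same size. Both $p^+$ and $p^-$ are therefore within $O(E^{2+1/32})$ of $p_{\rm gas}$, and Eq. (8) proves Eq. (4).

At the vacuum edge the first step is not needed. There $H=K+(U/J)\sum_{i<j}\delta_{x_i,x_j}$ on the full Fock space, and $f=g+4\pi J/U$ solves the two-body equation at every site. The third step proceeds as for the gas, and in the fourth we take $\psi=\psi_1$. No restriction on $J/U$ arises.

We now turn to imaging. Within the local density approximation, integrating $n-n_0$ over the local chemical potential gives the singular pressure [19]. The integral may start in the plateau at $\delta=-T|\ln T|$, where Eq. (4) and comparison with the ideal gas give $P_s=O(T^{2+\epsilon})$.

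Equation (4) then specifies which data must collapse. Take any two edges covered by the theorem, with different fillings, doping signs or couplings, at temperatures with equal $ma^2T$. Their curves $P_s/mT^2$ against $\delta/T$ agree to $O(T^\epsilon)$ on every bounded interval. This includes all the logarithmic corrections that the one-variable law omits. It also shows that $\Phi$ is independent of the shape of $v$ to the same accuracy.

The density $n_s=s(n-n_0)$ obeys a similar bound. Both pressures are convex in $\delta$, so taking difference quotients with step $\eta=E^{1+\epsilon/2}$ gives
$$n_{\rm gas}(\delta-\eta,T)-C\eta\le n_s\le n_{\rm gas}(\delta+\eta,T)+C\eta .\tag{22}$$

Given $m$ and $a$, a single isotherm locates the quantum critical point. A trial state of separated Dirichlet boxes of side $T^{-1/2}$, each holding at most one particle, gives $p_{\rm gas}(-T,T)\ge cT^2$. The ideal gas gives $p_{\rm gas}(-yT,T)\le Ce^{-y}T^2$ for $y\ge1$. By convexity, $n_{\rm gas}\ge c'T$ for all $\delta\ge-T$. Equation (4) then shows that $P_s(\hat\mu,T)=p_{\rm gas}(0,T)$ has a solution within $T$ of $\mu_c$, and that every such solution satisfies
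$$|\hat\mu-\mu_c|\le CT^{1+\epsilon}.$$
This estimate does not assume that the curves $n_s/T$ have a common crossing point.

Results for the continuum gas also carry over to the doped insulator. For nonnegative, radial, compactly supported potentials, Ref. [11] proves that the ground-state energy density at density $\rho\to0$ is
$$e_{\rm gas}(\rho)=\frac{2\pi\rho^2y}{m}\Big[1-y|\ln y|+\big(2\gamma+\tfrac12+\ln\pi\big)y+o(y)\Big],\qquad y=\frac1{|\ln\rho a^2|}.$$
It follows that $\delta\rho-p_{\rm gas}(\delta,0)$ is at most $-\rho^2/m$ at $\delta=\pm\rho/m$, while it vanishes at $\delta=0$. By concavity and Eq. (4), the Legendre transforms of both pressures are attained in $|\delta|\le\rho/m$. The Bose-Hubbard ground-state energy per site is therefore
$$e(n_0+s\rho)=e_M+s\mu_c\rho+e_{\rm gas}(\rho)+O(\rho^{2+\epsilon}).\tag{23}$$
In particular, $\mu_c$ is the true edge of the lobe and the density is continuous there.

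In conclusion, the scaling form predicted in Ref. [8] holds at the lobe edges of the strongly interacting 2D Bose-Hubbard model, with a power-law error that is uniform in $\delta/T$. This replaces the approximate one-variable collapse of Ref. [5] by a controlled two-variable one. We have not evaluated $C$ or the threshold on $J/U$, so we make no claim about the particular couplings or the crossover temperature of Ref. [5]. The exponent $1/32$ is probably far from optimal, since power counting suggests an error of order $E^3$ up to logarithms. The tip of the lobe, where the dynamical exponent is one, is not covered.
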